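\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Pf}{\mathbf{P}}
\newcommand{\Ef}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem*{sparse}{Sparseness Condition}

\allowdisplaybreaks

\title{Absence of Continuous Symmetry Breaking for Two-Dimensional Lattice Models Defined by Measurable Interactions}
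\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lattice models with a continuous symmetry describe magnets, crystals, and interfaces. According to the Mermin--Wagner principle, in two dimensions such a symmetry is not broken and interfaces delocalize. The known proofs require some smoothness or continuity of the interaction. This paper shows that measurability is enough. For every bounded measurable translation-invariant interaction of finite range, all Gibbs measures are invariant under every connected Lie group of symmetries, and for compact groups this holds at a polynomial rate in total variation. A random surface on the torus has at least logarithmic variance for every even potential $U$ that is bounded below and satisfies $0<\int e^{-U}<\infty$. Correlations in $O(N)$ models on the torus decay at least polynomially under arbitrary measurable hard constraints. The proofs observe the spins through a small noise and analyze the resulting filter. Continuity in total variation of images of an absolutely continuous measure takes the place of regularity of the interaction.
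\end{abstract}

\section{Introduction}\label{sec:intro}

This paper proves the Mermin--Wagner theorem and delocalization of two-dimensional random surfaces without regularity assumptions on the interaction. The first statement says that Gibbs measures on $\Zb^2$ inherit the continuous symmetries of the interaction. The second is its version for the shifts of a real-valued height function. Both are usually proved with a spin wave, that is, by applying the symmetry with a parameter that varies slowly from site to site. If the interaction has two derivatives, then the cost of this deformation is quadratic in the gradient of the parameter, and in two dimensions the total cost can be made small.

Mermin and Wagner \cite{MW} and Mermin \cite{Mermin} treated Heisenberg and plane rotator models. Dobrushin and Shlosman \cite{DS} proved invariance of all Gibbs measures for smooth interactions and compact connected Lie groups; see also Pfister \cite{Pfister} and Fr\"ohlich and Pfister \cite{FP}. McBryan and Spencer \cite{MS} and Shlosman \cite{Shlosman} obtained polynomial decay of correlations. Ioffe, Shlosman, and Velenik \cite{ISV} extended these results to continuous interactions and to certain integrable singularities, and Gagnebin and Velenik \cite{GV} studied continuous interactions of long range.

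For random surfaces with a nearest-neighbor potential $U$, Brascamp, Lieb, and Lebowitz \cite{BLL} proved logarithmic lower bounds on the variance under conditions on the derivatives of $U$. Mi{\l}o\'s and Peled \cite{MP} adapted a method of Richthammer \cite{Richthammer} and proved such a bound on the torus when $U$ is twice continuously differentiable on an interval and infinite outside it. This answered questions from \cite{BLL} and from Velenik \cite{Velenik}. Cohen-Alloro and Peled \cite{CP} found a substitute, for monotone potentials, for the reflection positivity used in \cite{MP}. Peled and Spinka \cite{PS} survey spin models and mention unpublished work of Gagnebin, Mi{\l}o\'s, and Peled on hard constraints.

These conclusions are expected to be independent of the particular form of the interaction; see \cite{ISV,MP,Velenik}. To our knowledge, the problem of removing the regularity assumptions altogether has remained open, even for bounded interactions. The method of \cite{ISV} writes the weight $e^{-U}$ as a smooth function plus a small nonnegative remainder, and the method of \cite{MP} uses smoothness away from the endpoints of the constraint. Neither is available, for example, when $e^{-U}$ is the indicator of a Cantor set of positive measure. Theorems~\ref{thm:gibbs} and \ref{thm:torus} solve the problem for all Gibbs measures of bounded finite-range interactions, and for periodic nearest-neighbor surfaces and $O(N)$ models with arbitrary hard constraints. Theorem~\ref{thm:torus} also improves the exponent $2/3$ in the small-ball estimate of \cite{MP} to the optimal exponent $1$.

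The approach comes from stochastic control. Feinberg, Ishizawa, Kasyanov, and Kraemer \cite{FIKK} proved continuity of filters for systems defined by explicit equations whose noise densities are only measurable. Their key idea is that a small diffeomorphic displacement changes an absolutely continuous measure little in total variation, because by Lusin's theorem the density is continuous after a small set is discarded. This fact has no rate, so it cannot bound the cost of a spin wave directly. We therefore introduce an observation equation, which moves each spin along its symmetry orbit by an independent Gaussian amount of a small fixed variance, and we apply the fact to the filter. It shows that, given the observations, most interactions are almost constant, and so posterior correlations decay exponentially. An exact identity then expresses the cost of a spin wave for the observations as a quadratic form in the differences of the wave, whose coefficients are the posterior covariances.

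Several tools are borrowed. Posterior correlations are estimated by exchanging clusters between two copies, as in van den Berg \cite{vdB}, Sheffield \cite{Sheffield}, and van den Berg and Gandolfi \cite{vdBG}. Conditioning on Gaussian observations underlies stochastic localization \cite{Eldan,EM}, and the regularity of weakly perturbed Gibbs measures is studied in \cite{EFHR}. Treating exceptional bonds as a subcritical percolation is an idea of \cite{ISV}, and controlling them by chessboard estimates follows \cite{MP}.

Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:main} lists the assumptions and states the main results. Section~\ref{sec:filter} defines the filter and gives an inequality valid for all interactions. Section~\ref{sec:tv} turns it into estimates in total variation. Section~\ref{sec:examples} contains examples, and the proofs are collected in Section~\ref{sec:proofs}.

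\section{Notation and Basic Definitions}\label{sec:notation}

Distances in $\Zb^2$ are measured in the maximum norm $|x|$, and $\Lambda_n:=\{x:|x|\le n\}$. The spin space $S$ is a standard Borel space with a $\sigma$-finite measure $\lambda$. We fix an integer $R\ge1$ and a translation-invariant family of nonempty subsets of $\Zb^2$ of diameter at most $R$, called \emph{cells}. Each cell $A$ carries a Borel weight $w_A=e^{-U_A}:S^A\to[0,\infty)$, and $w_{A+x}$ is the translate of $w_A$.

For a finite set $V\subset\Zb^2$ and $\omega\in S^{\Zb^2}$, let
\[
W_V:=\prod_{A\cap V\ne\emptyset}w_A,\qquad
Z_V^\omega:=\int W_V(\theta_V,\omega_{V^c})\,\lambda^V(d\theta_V).
\]
If $0<Z_V^\omega<\infty$, then $\gamma_V^\omega$ denotes the law of the configuration that equals $\omega$ outside $V$ and has density $W_V/Z_V^\omega$ in $V$. We write $\gamma_Vf(\omega):=\int f\,d\gamma_V^\omega$ and $\gamma_n:=\gamma_{\Lambda_n}$. A probability measure $\mu$ is \emph{Gibbs in $V$} if $\gamma_V^\omega$ is defined $\mu$-a.s.\ and is the conditional law given the spins outside $V$. It is then Gibbs in every subset of $V$. A \emph{Gibbs measure} is Gibbs in every finite set. For $D\subset\Zb^2$, let $\|\mu-\mu'\|_D$ be the supremum of $|\mu(E)-\mu'(E)|$ over the events $E$ determined by the spins in $D$.

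A \emph{symmetry group} is a Lie group $G$ with a jointly Borel action on $S$ that preserves $\lambda$ and satisfies $w_A(g\theta)=w_A(\theta)$ for all $A$, $g$, and $\theta$. Here $g$ acts on all spins at once. The image of a measure $\mu$ under $g$ is denoted by $g\mu$, so that $\gamma_V^{g\omega}=g\gamma_V^\omega$. A \emph{flow} is a symmetry group $(T_t)_{t\in\Rb}$. For a real vector $z=(z_x)$ we put $(T_z\theta)_x:=T_{z_x}\theta_x$. Thus
\begin{equation}\label{eq:inv}
w_A(T_{z+t\one}\theta)=w_A(T_z\theta),\qquad t\in\Rb,
\end{equation}
where $\one$ is the vector of ones. The vector $z\one_I$ equals $z$ on $I$ and $0$ elsewhere.

\begin{definition}[Rough cells]
Fix a flow and $\eps,\delta>0$. Let $\zeta$ have independent $N(0,2\eps^2)$ coordinates. A cell $A$ is $(\eps,\delta)$-rough at $\theta$ if $w_A(\theta)>0$ and, for some $I\subset A$,
\[
\Pr\big(|w_A(T_{\zeta\one_I}\theta)-w_A(\theta)|>\delta w_A(\theta)\big)>\delta^2.
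\]
\end{definition}

Roughness of $A$ depends only on $\theta_A$. The following condition, with parameters $(\eps,\delta)$, concerns a flow, a probability measure $\mu$, and a set $V$.

\begin{sparse}
For all $k\ge1$ and all pairwise disjoint cells $A_1,\ldots,A_k\subset V$,
\[
\mu\big(A_1,\ldots,A_k\text{ are $(\eps,\delta)$-rough}\big)\le\delta^k.
\]
\end{sparse}

The letters $C$ and $c$ denote positive constants whose values may change from line to line.

\section{Symmetry of Gibbs Measures Generated by Measurable Interactions}\label{sec:main}

We begin with arbitrary boundary conditions.

\begin{assumption}\label{ass:gibbs}
The measure $\lambda$ is a probability, and
\begin{enumerate}
\item[\rm(i)] $0<Z_V^\omega<\infty$ for all finite $V$ and all $\omega$;
\item[\rm(ii)] for each cell $A$, the laws of $\theta_A$ under the measures $\gamma_A^\omega$ are absolutely continuous with respect to $\lambda^A$ uniformly in $\omega$.
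\end{enumerate}
\end{assumption}

Conditions (i) and (ii) hold whenever the functions $U_A$ are bounded, because the densities in (ii) are then uniformly bounded. Corollary~\ref{cor:L4} gives unbounded examples.

\begin{theorem}[Absence of symmetry breaking]\label{thm:gibbs}
Let Assumption~\ref{ass:gibbs} hold, and let $G$ be a connected symmetry group.
\begin{enumerate}
\item[\rm(a)] Every Gibbs measure is $G$-invariant.
\item[\rm(b)] If $G$ is compact, then there are $C,c>0$ such that, for all $\omega$, all $g\in G$, and all $1\le m\le n$,
\[
\|\gamma_n^\omega-g\gamma_n^\omega\|_{\Lambda_m}\le C(m/n)^c .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Deferred to Section~\ref{sec:proofs}.
\end{proof}

Under hard constraints, some boundary conditions freeze the spins; see Example~\ref{ex:frozen}. As in \cite{MP}, we then use the torus $\Tb_L:=(\Zb/L\Zb)^2$ with even $L\ge4$. The cells are the nearest-neighbor edges, they all carry the same symmetric weight $w(s,s')$, and $|v|$ is the distance from $v$ to $0$ in the torus. Let
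\begin{equation}\label{eq:torus}
\mu_L(d\theta):=\frac1{Z_L}\prod_{\{x,y\}}w(\theta_x,\theta_y)\prod_x\lambda(d\theta_x).
\end{equation}

\begin{assumption}[Random surfaces]\label{ass:surface}
$S=\Rb$, $\lambda$ is Lebesgue measure, and $w(s,s')=e^{-U(s-s')}$, where $U:\Rb\to(-\infty,+\infty]$ is even, Borel, and bounded below, and $0<\int e^{-U}<\infty$. In \eqref{eq:torus} the height $\theta_0$ is fixed at $0$. The flow is $T_ts=s+t$.
\end{assumption}

\begin{assumption}[$O(N)$ models]\label{ass:spin}
$S$ is the unit sphere in $\Rb^N$, $N\ge2$, $\lambda$ is the uniform distribution, and $w(s,s')=e^{-U(s\cdot s')}$, where $U:[-1,1]\to(-\infty,+\infty]$ is Borel, bounded below, and finite on a set of positive measure. The flows are the one-parameter subgroups of $SO(N)$.
\end{assumption}

These are the usual conditions ensuring that \eqref{eq:torus} is well defined.

\begin{theorem}[Delocalization and decay of correlations]\label{thm:torus}
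The following estimates hold for all $v\in\Tb_L\setminus\{0\}$, with constants that do not depend on $L$ or $v$.
\begin{enumerate}
\item[\rm(a)] Under Assumption~\ref{ass:surface}, for every $t\ge1$ the total variation distance between the laws of $\theta_v$ and $\theta_v+t$ is at most $Ct/\sqrt{\log(1+|v|)}$. Consequently,
\begin{equation}\label{eq:ball}
\sup_{a\in\Rb}\mu_L(a<\theta_v\le a+t)\le\frac{Ct}{\sqrt{\log(1+|v|)}},\qquad t\ge1,
\end{equation}
and the variance of $\theta_v$, which may be infinite, is at least $c\log|v|$ whenever $|v|\ge C$.
\item[\rm(b)] Under Assumption~\ref{ass:spin}, $\big|\int\theta_0\cdot\theta_v\,d\mu_L\big|\le C|v|^{-c}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Deferred to Section~\ref{sec:proofs}.
\end{proof}

The orders in (a) are attained by $U(s)=s^2$. The polynomial decay in (b) cannot be replaced by a faster one, as the low-temperature plane rotator shows \cite{FS}. We do not prove upper bounds on the variance, and we do not treat surfaces with nonperiodic boundary conditions.

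\section{Filters for Noisy Observations of Spins and Their Properties}\label{sec:filter}

Fix a flow, a number $\eps>0$, a finite set $V$, and $\omega$ with $0<Z_V^\omega<\infty$. Write $W:=W_V$ and $Z:=Z_V^\omega$. We merge the sites outside $V$ into one point $*$ and put $\bar V:=V\cup\{*\}$. A vector $\xi\in\Rb^{\bar V}$ is extended to $\Zb^2$ by $\xi_x:=\xi_*$ for $x\notin V$. Let $\nu:=N(0,\eps^2)$, and let $\varphi$ be the density of $\nu^{\bar V}$.

Let the state $\theta\sim\gamma_V^\omega$ and the noise $\xi\sim\nu^{\bar V}$ be independent. The observation is
\begin{equation}\label{eq:obs}
\eta_x:=T_{\xi_x-\xi_*}\theta_x,\qquad x\in\Zb^2.
\end{equation}
In particular, $\eta=\omega$ outside $V$. Since the flow preserves $\lambda$ and satisfies \eqref{eq:inv}, the pair $(\eta_V,\xi)$ has the law $Z^{-1}W(T_{-\xi}\eta)\varphi(\xi)\,\lambda^V(d\eta_V)\,d\xi$. Hence the filter, that is, the conditional law of $\xi$ given $\eta$, is
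\begin{equation}\label{eq:filter}
H(d\xi|\eta)=\frac{W(T_{-\xi}\eta)\varphi(\xi)\,d\xi}{p(\eta)},\qquad
p(\eta):=\int W(T_{-\xi}\eta)\varphi(\xi)\,d\xi .
\end{equation}

Given $\eta$, let $\xi'$ be an independent second sample from $H(\cdot|\eta)$. For $I\subset\bar V$, let $\sigma_I$ exchange the coordinates of $\xi$ and $\xi'$ that belong to $I$. For a cell $A$ meeting $V$, define
\[
u_A:=w_A(T_{-\xi}\eta)\,w_A(T_{-\xi'}\eta),\qquad
\underline u_A:=\min_{I\subset\bar V}u_A\circ\sigma_I .
\]
Almost surely $u_A>0$. Given $(\eta,\xi,\xi')$, declare these cells \emph{open} independently with probabilities $1-\underline u_A/u_A$. Two points of $\bar V$ are adjacent if they lie in a common open cell, and the connected components are called \emph{clusters}. For $D,D'\subset\bar V$ we write $D\conn D'$ if some cluster meets both sets. Denote by $\Pf^\omega$ the law of this construction, and put
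\[
q(D,D'):=\Pf^\omega(D\conn D')^{1/2}.
\]
The next theorem plays the role of the spin-wave estimate. It contains no derivatives of the interaction.

\begin{theorem}[Spin-wave inequality]\label{thm:wave}
For all $D\subset V$, $t\in\Rb$, and $\tau\in\Rb^{\bar V}$ with $\tau_*=0$,
\begin{equation}\label{eq:wave}
\begin{split}
\|\gamma_V^\omega-T_t\gamma_V^\omega\|_D\le 2q(D,*)^2
&+\frac{|t|}{\eps}\Big(2\sum_{x,y\in\bar V}(\tau_x-\tau_y)^2q(x,y)\Big)^{1/2}\\
&+\frac{|t|}{\eps}\sum_{x\in\bar V}\big(|1-\tau_x|\,q(x,D)+|\tau_x|\,q(x,*)\big).
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
Deferred to Section~\ref{sec:proofs}.
\end{proof}

\section{Continuity in Total Variation and the Sparseness Condition}\label{sec:tv}

This section states the steps that lead from Theorem~\ref{thm:wave} to the main results. All of them are proved in Section~\ref{sec:proofs}.

We first recall \cite[Theorem~5.4(b)]{FIKK}. Consider an absolutely continuous probability measure on an open subset of $\Rb^k$, and injective maps $\phi(s,\cdot)$ of this set into $\Rb^k$ with nonsingular Jacobians. If $\phi$ and its Jacobian are jointly continuous, then the image of the measure under $\phi(s,\cdot)$ is continuous in $s$ in total variation. Along an orbit of the flow, equation \eqref{eq:obs} has additive noise. Thus we need only the classical case $\phi(s,z)=z+s$:
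\begin{equation}\label{eq:L1}
\lim_{s\to0}\int_{\Rb^k}|g(z+s)-g(z)|\,dz=0\qquad\text{for every integrable }g\ge0.
\end{equation}
It yields the following theorem. The dependence of $\eps$ on $\delta$ may be arbitrarily bad, but only one value of $\delta$ will be used.

\begin{theorem}[Rough cells are sparse]\label{thm:sparse}
Fix a flow and $\delta>0$.
\begin{enumerate}
\item[\rm(a)] Under Assumption~\ref{ass:gibbs}, there is $\eps>0$ such that, for every finite $V$, every measure that is Gibbs in $V$ satisfies the Sparseness Condition in $V$ with parameters $(\eps,\delta)$.
\item[\rm(b)] Under Assumption~\ref{ass:surface} or \ref{ass:spin}, there is $\eps>0$ such that every $\mu_L$ satisfies the Sparseness Condition in $\Tb_L$ with parameters $(\eps,\delta)$.
\end{enumerate}
\end{theorem}

If $\mu$ is Gibbs in $V$, put $\Pf:=\int\Pf^\omega\mu(d\omega)$. For $x\in V$, let $\Cc(x,r)$ be the event that the cluster of $x$ contains $*$ or a site at distance at least $r$ from $x$.

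\begin{theorem}[Clusters are small]\label{thm:cluster}
There is $\delta_0>0$, depending only on $R$, with the following property. Let $\mu$ be Gibbs in $V$ and satisfy the Sparseness Condition in $V$ with parameters $(\eps,\delta_0)$, where $\eps$ is the noise level in \eqref{eq:obs}. Let $r\ge1$, and let the sites $x_1,\ldots,x_k$ be at distance at least $r$ from $V^c$ and at least $2r$ from each other. Then
\[
\Pf\Big(\bigcap_{i=1}^k\Cc(x_i,r)\Big)\le\pi_r^k,\qquad \pi_r:=e^{3-r/R}.
\]
\end{theorem}

Theorems~\ref{thm:wave} and \ref{thm:cluster} give the next estimate. Conditioning on $E$ is allowed so that the estimate can be iterated over scales.

\begin{theorem}[Approximate invariance]\label{thm:core}
Let $\mu$ be Gibbs in $\Lambda_n$ and satisfy the Sparseness Condition in $\Lambda_n$ with parameters $(\eps,\delta_0)$. Let $E$ be an event determined by the spins outside $\Lambda_n$ with $\mu(E)\ge1/n$. Then, for $1\le m\le n/16$ and $t\in\Rb$,
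\[
\int\|\gamma_n^\omega-T_t\gamma_n^\omega\|_{\Lambda_m}\,\mu(d\omega|E)
\le\frac{C|t|}{\eps\sqrt{\log(n/m)}}+Ce^{-cn},
\]
where $C$ and $c$ depend only on $R$.
\end{theorem}

For a compact group $G$ with Haar probability $dg$, we call a function $f$ \emph{centered} if $\int_Gf(g\theta)\,dg=0$ for all $\theta$.

\begin{corollary}\label{cor:power}
Let $G$ be a compact connected symmetry group, and let $X_1,\ldots,X_d$ be a basis of its Lie algebra. Let $\mu$ be Gibbs in $\Lambda_n$, and suppose that for each flow $\exp(tX_i)$ it satisfies the Sparseness Condition in $\Lambda_n$ with parameters $(\eps_i,\delta_0)$. If $1\le m\le n$ and $f$ is a centered Borel function of the spins in $\Lambda_m$ with $|f|\le1$, then
\[
\int|\gamma_nf|\,d\mu\le C(m/n)^c,
\]
where $C$ and $c$ depend only on $R$, $G$, the basis, and $\eps_1,\ldots,\eps_d$.
\end{corollary}

\section{Examples and Applications}\label{sec:examples}

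\begin{example}[Interactions carried by Cantor sets]
{\rm Let $S=\Rb/2\pi\Zb$, and let $\Gamma=-\Gamma$ be a compact nowhere dense subset of positive measure. Give each pair of sites within distance $R$ the weight $\exp(\beta\one_\Gamma(s-s'))$, where $\beta>0$. Every continuous minorant of this weight is at most $1$. For large $\beta$, the remainder in any decomposition of the type used in \cite{ISV} therefore carries almost all the mass. Theorem~\ref{thm:gibbs} applies for all $\beta$ and $R$. Similarly, let $\Gamma\subset\Rb$ be any symmetric Borel set of finite positive measure. By Theorem~\ref{thm:torus}(a), the uniformly distributed surface whose nearest-neighbor increments lie in $\Gamma$ delocalizes. The hammock potential of \cite{BLL,MP} is the case $\Gamma=[-1,1]$.}
\end{example}

The next corollary allows singularities of both signs.

\begin{corollary}[Unbounded potentials]\label{cor:L4}
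Consider the nearest-neighbor $O(N)$ model on $\Zb^2$, $N\ge2$, with the weight $w(s,s')=e^{-U(s\cdot s')}$, where $U$ is a real-valued Borel function and $w(\cdot,s')\in L^4(\lambda)$. Then the conclusions of Theorem~\ref{thm:gibbs} hold for $G=SO(N)$.
\end{corollary}

\begin{proof}
We verify Assumption~\ref{ass:gibbs}. Since $w>0$, we have $Z_V^\omega>0$. Integrating first the even and then the odd sites and using H\"older's inequality gives $Z_V^\omega<\infty$.

Rotations act continuously on $L^4(\lambda)$, so the set of functions $w(\cdot,s')$, $s'\in S$, is compact in $L^4(\lambda)$. The unnormalized conditional density on an edge has the form
\[
w(s,s')\,(f_1f_2f_3)(s)\,(f_4f_5f_6)(s')
\]
with $f_1,\ldots,f_6$ in this set. By H\"older's inequality, this is a continuous multilinear map from $L^4(\lambda)^6$ to $L^1(\lambda^2)$. The unnormalized densities thus lie in a compact set of positive functions in $L^1(\lambda^2)$. The same holds after normalization, and compact subsets of $L^1$ are uniformly integrable.
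\end{proof}

The following variant of an example in \cite{ISV} shows that, under hard constraints, the estimate in Theorem~\ref{thm:gibbs}(b) can fail for some boundary conditions.

\begin{example}[Frozen boundary conditions]\label{ex:frozen}
{\rm Let $S=\Rb/2\pi\Zb$, and let the nearest-neighbor weight be the indicator that two spins are at distance at most $1$. Take $\omega_x=(1-n^{-2})x_1$, where $x_1$ is the first coordinate of $x$. Then $Z_{\Lambda_n}^\omega>0$. The four increments around a unit square sum to zero because $4<2\pi$. Hence every admissible configuration lifts to a real function on $\Lambda_{n+1}$ with increments at most $1$ and boundary values $(1-n^{-2})x_1$. Along the horizontal axis this forces $\theta_0$ to lie within $(n+1)/n^2$ of $0$.}
\end{example}

\section{Proofs of Theorems~\ref{thm:wave}, \ref{thm:sparse}--\ref{thm:core}, Corollary~\ref{cor:power}, and Theorems~\ref{thm:gibbs} and \ref{thm:torus}}\label{sec:proofs}

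We first prove the spin-wave inequality, then the statements of Section~\ref{sec:tv}, and finally the main results. In the next lemma and in the proof of Theorem~\ref{thm:wave}, expectations refer to $\Pf^\omega$.

\begin{lemma}\label{lem:swap}
Given $\eta$ and the set $\Oc$ of open cells, the law of $(\xi,\xi')$ is invariant under $\sigma_I$ for every union of clusters $I$. Consequently, if $f=f(\eta,\xi_D)$ and $g=g(\eta,\xi_{D'})$ are square integrable, and $f',g'$ are their values at $\xi'$, then
\begin{equation}\label{eq:cov}
\Cov(f,g|\eta)=\tfrac12\,\Ef\big[(f-f')(g-g')\one\{D\conn D'\}\,\big|\,\eta\big].
\end{equation}
\end{lemma}

\begin{proof}
Given $\eta$, the triple $(\xi,\xi',\Oc)$ has the density
\[
p(\eta)^{-2}\varphi(\xi)\varphi(\xi')\prod_{A\in\Oc}(u_A-\underline u_A)\prod_{A\notin\Oc}\underline u_A .
\]
The product $\varphi(\xi)\varphi(\xi')$ and each $\underline u_A$ are invariant under all exchanges. An open cell, viewed as a subset of $\bar V$, is contained in $I$ or disjoint from $I$, and in both cases $u_A\circ\sigma_I=u_A$. This proves the first claim.

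Formula \eqref{eq:cov} without the indicator is the usual expression for a covariance. When $D\conn D'$ fails, the exchange on the union of the clusters meeting $D$ reverses the sign of $f-f'$ and preserves $g-g'$. This event therefore contributes zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
\emph{Step 1: the cost of the wave.}
Put $\bar\xi:=\Ef[\xi|\eta]$ and $c_{xy}:=\Ef\Cov(\xi_x,\xi_y|\eta)$. By \eqref{eq:inv}, the factor $W(T_{-\xi}\eta)$ in \eqref{eq:filter} is constant in the direction $\one$. Hence, given $\eta$, the variable $\one\cdot\xi$ has the law $N(0,|\bar V|\eps^2)$ and is independent of the projection of $\xi$ on $\one^\perp$. Therefore
\begin{equation}\label{eq:sumrule}
\one\cdot\bar\xi=0,\qquad\sum_{y\in\bar V}c_{xy}=\eps^2\quad\text{for all }x\in\bar V.
\end{equation}
The law of total variance gives
$\eps^2\sum_x\tau_x^2=\Ef(\tau\cdot\bar\xi)^2+\sum_{x,y}\tau_x\tau_yc_{xy}$.
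Together with \eqref{eq:sumrule}, this yields the identity
\[
\Ef(\tau\cdot\bar\xi)^2=\frac12\sum_{x,y\in\bar V}(\tau_x-\tau_y)^2c_{xy}.
\]
Both $\xi_x$ and $\xi'_x$ have the law $\nu$, so $\|\xi_x-\xi_x'\|_4\le2\cdot3^{1/4}\eps$. By \eqref{eq:cov} and H\"older's inequality, $|c_{xy}|\le4\eps^2q(x,y)$. Thus
\begin{equation}\label{eq:cost}
\Ef(\tau\cdot\bar\xi)^2\le2\eps^2\sum_{x,y\in\bar V}(\tau_x-\tau_y)^2q(x,y).
\end{equation}

\emph{Step 2: separating $D$ from the boundary.}
We have $\theta_x=T_{\xi_*-\xi_x}\eta_x$. Define $\hat\theta_x:=T_{\xi'_*-\xi_x}\eta_x$ for $x\in D$. When $D\conn*$ fails, the exchange on the cluster of $*$ turns $\theta_D$ into $\hat\theta_D$. By Lemma~\ref{lem:swap}, the laws of $\theta_D$ and $\hat\theta_D$ are at total variation distance at most $q(D,*)^2$.

Let $f:S^D\to[0,1]$ be Borel, and put $h(t):=\Ef f(T_t\hat\theta_D)$ and $\hat f:=f(\hat\theta_D)$. The substitution $\xi\mapsto\xi+t\one$ in \eqref{eq:filter} gives
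\[
h(t)=\Ef\Big[\hat f\exp\Big(-\frac{t\,\one\cdot\xi}{\eps^2}-\frac{t^2|\bar V|}{2\eps^2}\Big)\Big].
\]
So $h$ is smooth, and $h'(0)=-\eps^{-2}\Ef[\hat f\,\one\cdot\xi]$. It suffices to bound $|h'(0)|$ by the coefficient of $|t|$ in \eqref{eq:wave}. Indeed, the same bound for $h'(t)$ then follows on replacing $f$ by $f\circ T_t$.

\emph{Step 3: a change of variables.}
With respect to the product of $\lambda^V$ and Lebesgue measure, $(\eta_V,\xi,\xi')$ has the density
\[
\frac{W(T_{-\xi}\eta)W(T_{-\xi'}\eta)\varphi(\xi)\varphi(\xi')}{Z\,p(\eta)}\,\one\{p(\eta)>0\},
\]
and $p<\infty$ almost everywhere. The map $(\eta,\xi,\xi')\mapsto(T_{s\tau}\eta,\xi+s\tau,\xi'+s\tau)$ preserves the reference measure, both factors $W$, and the set $\{p>0\}$. It also preserves $\hat f$, because $\tau_*=0$. Moreover,
\[
p(T_{s\tau}\eta)=\int W(T_{-\xi}\eta)\varphi(\xi+s\tau)\,d\xi .
\]
With $X:=\eps^{-2}\tau\cdot\xi$ and $X':=\eps^{-2}\tau\cdot\xi'$, we obtain
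\[
\Ef\hat f=\Ef\Bigg[\hat f\;\frac{\exp\big(-sX-sX'-s^2\,\tau\cdot\tau/(2\eps^2)\big)}{\Ef[e^{-sX}|\eta]}\Bigg],\qquad s\in\Rb.
\]
By Jensen's inequality the denominator is at least $\exp(-s\Ef[X|\eta])$, and $X$ and $X'$ have all exponential moments. We may therefore differentiate under the expectation at $s=0$, which gives
\[
\Ef\big[\hat f\,(\tau\cdot\xi+\tau\cdot\xi'-\tau\cdot\bar\xi)\big]=0 .
\]
Subtracting this from $\Ef[\hat f\,\one\cdot\xi]$ and using $\one\cdot\bar\xi=0$, we find
\begin{equation}\label{eq:three}
-\eps^2h'(0)=\Ef\big[\hat f\,(\one-\tau)\cdot(\xi-\bar\xi)\big]
-\Ef\big[\hat f\,\tau\cdot(\xi'-\bar\xi)\big]-\Ef\big[\hat f\,\tau\cdot\bar\xi\,\big].
\end{equation}

\emph{Step 4: conclusion.}
By \eqref{eq:cov}, every function of $\xi_D$ with values in $[0,1]$ has covariance with $\xi_x$ under $H(\cdot|\eta)$ at most
\[
\tfrac12\,\Ef\big[|\xi_x-\xi_x'|\one\{x\conn D\}\,\big|\,\eta\big]
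\]
in absolute value. This bound does not depend on the function, and its expectation is at most $\eps q(x,D)$. Given $(\eta,\xi')$, the vector $\xi$ has the law $H(\cdot|\eta)$, and $\hat f$ is such a function. Hence $|\Ef[\hat f(\xi_x-\bar\xi_x)]|\le\eps q(x,D)$. Given $(\eta,\xi)$, the variable $\hat f$ is a function of $\xi'_*$, and the same argument gives $|\Ef[\hat f(\xi'_x-\bar\xi_x)]|\le\eps q(x,*)$. The last term of \eqref{eq:three} is bounded by the square root of \eqref{eq:cost}. This proves \eqref{eq:wave}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We first show that, whenever $\lambda$ is a probability,
\begin{equation}\label{eq:roughsmall}
\lim_{\eps\to0}\lambda^A\big(A\text{ is $(\eps,\delta)$-rough}\big)=0 .
\end{equation}
Let $g:=\arctan w_A$ and $s\in\Rb^A$. Since each $T_z$ preserves $\lambda^A$,
\[
\int|g(T_s\theta)-g(\theta)|\,\lambda^A(d\theta)
=\int\!\!\int_{[0,1]^A}|g(T_{z+s}\theta)-g(T_z\theta)|\,dz\,\lambda^A(d\theta).
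\]
For each $\theta$ the inner integral tends to $0$ as $s\to0$, by \eqref{eq:L1} applied to the restriction of $z\mapsto g(T_z\theta)$ to $[-1,2]^A$. By bounded convergence, $w_A\circ T_s\to w_A$ in measure. Hence, for each $I\subset A$, the joint probability in $(\theta,\zeta)$ that $w_A(\theta)>0$ and $|w_A(T_{\zeta\one_I}\theta)-w_A(\theta)|>\delta w_A(\theta)$ tends to $0$ with $\eps$. Markov's inequality gives \eqref{eq:roughsmall}.

(a) There are finitely many cells up to translation. By \eqref{eq:roughsmall} and Assumption~\ref{ass:gibbs}(ii), for small $\eps$ we have $\gamma_A^\omega(A\text{ is rough})\le\delta$ for all $A$ and $\omega$. Conditioning successively on the spins outside each of the disjoint cells proves (a).

(b) Adding a constant to $U$, we may assume that $w\le1$. Under Assumption~\ref{ass:spin}, let $\rho_\eps$ be the measure in \eqref{eq:roughsmall} for an edge. Under Assumption~\ref{ass:surface}, an edge is rough exactly when its increment belongs to a symmetric set $\Gamma_\eps\subset\Rb$, and we put $\rho_\eps:=\int_{\Gamma_\eps}e^{-U}$. For $s\in\Gamma_\eps$,
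\[
\delta^3e^{-U(s)}\le\sum_{j=1}^2\Ef\big|e^{-U(s+\zeta_j)}-e^{-U(s)}\big|,\qquad\zeta_j\sim N(0,2j\eps^2).
\]
We integrate in $s$ and use \eqref{eq:L1}. Thus $\rho_\eps\to0$ under either assumption.

Next, $Z_L\ge c^{L^2}$. To see this, choose $b>0$ such that $\{w\ge b\}$ has positive measure. This set fills at least $99/100$ of some measurable rectangle $S_1\times S_2$ of finite positive measure. After $S_1$ is replaced by a subset of positive measure, for each $s\in S_1$ the inequality $w(s,\cdot)\ge b$ holds on at least $7/8$ of $S_2$. Restrict the even spins to $S_1$. For surfaces, the pinned height may be moved into $S_1$ without changing $Z_L$. The integral over each odd spin is then at least $b^4\lambda(S_2)/2$, and the bound follows.

The measure $\mu_L$ is reflection positive for reflections through lines of sites. Indeed, given the spins on the two fixed lines, the two halves of the torus are independent, and their laws are mirror images. For surfaces this is applied to the law of the increments. That law does not depend on the pinned site, so this site may be placed on a fixed line. Let $F_z$ be the event that the unit square with lower left corner $z$ has a rough edge. It is invariant under the reflections of that square. The chessboard estimate for reflection positive measures (see \cite{FILS,Biskup}, and \cite{MP} for surfaces) states that
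\[
\mu_L\Big(\bigcap_{z\in J}F_z\Big)\le\mu_L\Big(\bigcap_{z\in\Tb_L}F_z\Big)^{|J|/L^2},\qquad J\subset\Tb_L .
\]

If all $F_z$ occur, then each of the $L^2/4$ disjoint squares with $z\in2\Tb_L$ has a rough edge. There are $4^{L^2/4}$ ways to select one edge in each of these squares. For spins, the unnormalized weight of the event that the selected edges are rough is at most $\rho_\eps^{L^2/4}$. For surfaces, we extend the selected edges to a spanning tree, bound the weights of the other edges by $1$, and integrate the increments along the tree. This gives the bound $\rho_\eps^{L^2/4}(\int e^{-U})^{3L^2/4-1}$. In both cases $\mu_L(\bigcap_zF_z)\le(C\rho_\eps)^{L^2/4}$.

Any $k$ distinct edges belong to at least $k/4$ squares. For small $\eps$, they are therefore all rough with probability at most $(C\rho_\eps)^{k/16}\le\delta^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
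Choose $K\ge4$, depending only on $R$, that bounds $2^{|A|}$ and the number of cells within distance $3R$ of $A$, for every cell $A$. Let the Sparseness Condition hold with $\delta\le1/(216K)$. Call a cell \emph{deep} if its distance from $V^c$ exceeds $R$. We first prove that, for deep cells $A_1,\ldots,A_l$ at mutual distances greater than $3R$,
\begin{equation}\label{eq:open}
\Pf(A_1,\ldots,A_l\text{ are open})\le(216K\delta)^{l/3}.
\end{equation}

For a deep cell $A$ and $z\in\Rb^A$, let $\xi^z$ be the vector $\xi$ with its coordinates in $A$ replaced by $z$. We say that $A$ is \emph{good for} $\xi$ if every cell $B$ meeting $A$ satisfies $w_B(T_{-\xi}\eta)>0$ and
\begin{equation}\label{eq:good}
\nu^A\big\{z:|w_B(T_{-\xi^z}\eta)-w_B(T_{-\xi}\eta)|>\delta w_B(T_{-\xi}\eta)\big\}\le\delta .
\end{equation}
Otherwise $A$ is \emph{bad for} $\xi$. Fix $J\subset\{1,\ldots,l\}$.

\emph{Bad cells.}
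By \eqref{eq:inv} and \eqref{eq:obs}, we have $w_B(T_{-\xi}\eta)=w_B(\theta)$, which is a.s.\ positive, and $w_B(T_{-\xi^z}\eta)=w_B(T_{(\xi-z)\one_A}\theta)$. Given $\theta$, goodness of $A$ thus depends only on $\xi_A$, and these events are independent for $A_1,\ldots,A_l$. If $z\sim\nu^A$ is independent of $\xi$, then $\xi_A-z$ has independent $N(0,2\eps^2)$ coordinates. So if $B$ is not rough at $\theta$, Markov's inequality shows that \eqref{eq:good} fails with conditional probability at most $\delta$. Cells meeting different $A_j$ are disjoint and lie in $V$. Expanding the product below and using the Sparseness Condition, we get
\begin{equation}\label{eq:bad}
\Pf(A_j\text{ is bad for }\xi\text{ for all }j\in J)
\le\Ef\prod_{j\in J}\Big(K\delta+\sum_{B\cap A_j\ne\emptyset}\one\{B\text{ is rough}\}\Big)\le(2K\delta)^{|J|}.
\end{equation}
The same bound holds for $\xi'$, because $(\eta,\xi')$ and $(\eta,\xi)$ have the same law.

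\emph{Good open cells.}
Condition on $\eta$ and on the coordinates of $\xi$ and $\xi'$ outside $\bigcup_{j\in J}A_j$. No cell meets two of the $A_j$. By \eqref{eq:filter}, the vectors $\xi_{A_j}$ and $\xi'_{A_j}$, $j\in J$, are conditionally independent. Hence so are the events
\[
G_j:=\{A_j\text{ is open, good for }\xi\text{, and good for }\xi'\}.
\]
Let $A=A_j$. The conditional density of $\xi_A$ with respect to $\nu^A$ is proportional to $\prod_{B\cap A\ne\emptyset}w_B(T_{-\xi}\eta)$. At a value for which $A$ is good, \eqref{eq:good} bounds this density by
\[
(1-K\delta)^{-1}(1-\delta)^{-K}\le2 .
\]
The same is true for $\xi'_A$.

If no good value exists, then $G_j$ has conditional probability zero. Otherwise, \eqref{eq:good} with $B=A$ provides $a>0$ such that $|w_A(T_{-z}\eta)-a|\le\delta a$ outside a set of $z$ of $\nu^A$-measure at most $\delta$. Under $\nu^A\otimes\nu^A$, each of the $2^{|A|}$ vectors obtained by choosing every coordinate from $\xi_A$ or from $\xi'_A$ has the law $\nu^A$. Therefore, outside a set of $\nu^A\otimes\nu^A$-measure at most $K\delta$,
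\[
\frac{\underline u_A}{u_A}\ge\Big(\frac{1-\delta}{1+\delta}\Big)^2\ge1-4\delta .
\]
The conditional probability of $G_j$ is thus at most $4(K\delta+4\delta)\le8K\delta$, and
\begin{equation}\label{eq:goodopen}
\Pf\Big(\bigcap_{j\in J}G_j\Big)\le(8K\delta)^{|J|}.
\end{equation}

If $A_j$ is open, then it is bad for $\xi$, or it is bad for $\xi'$, or $G_j$ occurs. There are $3^l$ assignments of these alternatives, and in each of them one alternative is used at least $l/3$ times. So \eqref{eq:bad} and \eqref{eq:goodopen} imply \eqref{eq:open}.

\emph{Counting chains.}
The theorem is trivial for $r<3R$. Let $r\ge3R$ and $j:=\lfloor r/R\rfloor-2$. On $\Cc(x_i,r)$ there is a chain of distinct open cells such that the first contains $x_i$, consecutive cells intersect in $\Zb^2$, and the last contains a site at distance at least $r$ from $x_i$. This chain has at least $r/R$ cells. Its first $j$ cells lie within distance $r-2R$ of $x_i$, so they are deep, and they are different for different $i$.

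There are at most $K^{kj}$ choices of these $kj$ cells. From each choice one can greedily select at least $kj/K$ cells at mutual distances greater than $3R$. By \eqref{eq:open},
\[
\Pf\Big(\bigcap_{i=1}^k\Cc(x_i,r)\Big)\le\big[K(216K\delta)^{1/(3K)}\big]^{kj}.
\]
Define $\delta_0$ so that the expression in brackets equals $e^{-1}$. Since $j\ge r/R-3$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $V:=\Lambda_n$, $D:=\Lambda_m$, and $\Pf_E:=\Pf(\cdot|E)$, so that $\Pf_E\le n\Pf$. The right-hand side of \eqref{eq:wave} is a concave function of the connection probabilities. By Jensen's inequality, the integral to be estimated is at most this right-hand side with $q(\cdot,\cdot)$ replaced by $\Pf_E(\cdot\conn\cdot)^{1/2}$.

Put $\ell:=\sqrt{mn}$ and $M:=\log(n/(2\ell))$. Then $4m\le\ell\le n/4$ and $M\ge\frac14\log(n/m)\ge\log2$. Define $\tau_*:=0$ and
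\[
\tau_x:=\begin{cases}1,&|x|\le\ell,\\ M^{-1}\log\big(n/(2|x|)\big),&\ell<|x|<n/2,\\ 0,&|x|\ge n/2.\end{cases}
\]
If $\tau_x\ne0$, then $x\conn*$ implies $\Cc(x,n/2)$. If $\tau_x\ne1$, then $x\conn D$ implies $\Cc(y,\sqrt n/2)$ for some $y\in D$. By Theorem~\ref{thm:cluster}, the first term of \eqref{eq:wave} is at most $Ce^{-cn}$. For the same reason, the sum in the second line of \eqref{eq:wave} and the terms of the double sum that involve $*$ total at most $Ce^{-c\sqrt n}\le C/M$. It remains to prove that
\begin{equation}\label{eq:energy}
\sum_{x,y\in V}(\tau_x-\tau_y)^2\,\Pf_E(x\conn y)^{1/2}\le C/M .
\end{equation}

By symmetry it suffices to sum over $x\ne y$ with $|x|\le|y|$ and $|x|<n/2$. Let
\[
a_x:=\max\{|x|,\ell\}^{-2},\qquad\Sigma:=\sum_{|x|<n/2}a_x .
\]
Then $1\le\Sigma\le CM$ and $(\tau_x-\tau_y)^2\le M^{-2}a_x|x-y|^2$. The event $x\conn y$ implies $\Cc(x,r)$ with $r:=\lceil|x-y|/3\rceil$. This $r$ is at most $n/2+1$, which does not exceed the distance from $x$ to $V^c$. For given $x$ and $r$ there are at most $Cr$ sites $y$. By the Cauchy--Schwarz inequality, the left-hand side of \eqref{eq:energy} is at most
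\begin{equation}\label{eq:alpha}
\frac{C\Sigma}{M^2}\sum_{1\le r\le n/2+1}r^3\alpha_r^{1/2},\qquad
\alpha_r:=\frac1\Sigma\sum_{|x|<n/2}a_x\Pf_E(\Cc(x,r)).
\end{equation}

Theorem~\ref{thm:cluster} gives $\alpha_r\le n\pi_r$. To obtain a better bound for small $r$, split the sites with $|x|<n/2$ into $4r^2$ residue classes modulo $2r$. Put $b_x:=\ell^2a_x\in[0,1]$ and $Y:=\sum_xb_x\one_{\Cc(x,r)}$, where the sum is over one class. Since $e^b\le1+2b$ on $[0,1]$, Theorem~\ref{thm:cluster} yields
\[
\Ef e^Y\le\Ef\prod_x\big(1+2b_x\one_{\Cc(x,r)}\big)\le\exp\Big(2\pi_r\sum_xb_x\Big).
\]
By Jensen's inequality, $\Ef[Y|E]\le\log(n\Ef e^Y)\le\log n+2\pi_r\sum_xb_x$. Summing over the classes and using $\ell^2\Sigma\ge n$, we obtain
\[
\alpha_r\le2\pi_r+4r^2n^{-1}\log n .
\]
We use this bound for $r\le\log^2n$ and the bound $n\pi_r$ for larger $r$. The sum over $r$ in \eqref{eq:alpha} is then bounded by a constant depending only on $R$, and \eqref{eq:energy} follows.
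\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
The products $\exp(t_1X_1)\cdots\exp(t_dX_d)$ with $|t_i|\le1$ cover a neighborhood of the identity. Since $G$ is compact and connected, every $g\in G$ is a product of a bounded number of elements $\exp(tX_i)$ with $|t|\le1$. Also,
$\|\gamma-gg'\gamma\|_D\le\|\gamma-g\gamma\|_D+\|\gamma-g'\gamma\|_D$
for every probability measure $\gamma$. For $1\le j\le k\le n$ put
\[
\Delta_{j,k}(\omega):=\int_G\|\gamma_k^\omega-g\gamma_k^\omega\|_{\Lambda_j}\,dg,
\]
and put $\Delta_{j,k}(\omega):=1$ if $\gamma_k^\omega$ is undefined. This function depends only on the spins in $\Lambda_{k+R}\setminus\Lambda_k$. It is $G$-invariant because Haar measure is invariant under conjugation.

By Theorem~\ref{thm:core}, applied in $\Lambda_k$, there is an integer $Q\ge16$ with the following property. If $k\ge Qj$, then the conditional mean of $\Delta_{j,k}$ is at most $1/4$ on every event of probability at least $1/k$ determined by the spins outside $\Lambda_k$. The event $\{\Delta_{j,k}>1/4\}$ cannot be such an event. Hence
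\begin{equation}\label{eq:exception}
\mu(\Delta_{j,k}>1/4)<1/k,\qquad Qj\le k\le n .
\end{equation}

Let $n_0:=\lceil\sqrt{mn}\,\rceil$ and $n_{i+1}:=Q(n_i+R)$. Let $J$ be the largest index with $n_J\le n$. Then $J\ge c\log(n/m)-C$. Define $f_0:=f$ and
\[
f_{i+1}:=\one\{\Delta_{n_i+R,\,n_{i+1}}\le1/4\}\,\gamma_{n_{i+1}}f_i,\qquad0\le i<J .
\]
We claim that $f_i$ is centered, depends only on the spins in $\Lambda_{n_i+R}$, and satisfies $|f_i|\le2^{-i}$. The first two properties pass to $f_{i+1}$ by the properties of $\Delta_{j,k}$ and the equality $\gamma_k^{g\omega}=g\gamma_k^\omega$. For the third, since $f_i$ is centered,
\[
|\gamma_{n_{i+1}}f_i(\omega)|
=\Big|\int_G\int f_i\,d\big(\gamma_{n_{i+1}}^\omega-g\gamma_{n_{i+1}}^\omega\big)\,dg\Big|
\le2\cdot2^{-i}\Delta_{n_i+R,\,n_{i+1}}(\omega).
\]
This proves the claim.

The tower property and \eqref{eq:exception} give
\[
\int|\gamma_nf_i|\,d\mu\le\int|\gamma_nf_{i+1}|\,d\mu+2^{-i}/n_{i+1}.
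\]
Summing over $i<J$, we conclude that $\int|\gamma_nf|\,d\mu\le2^{-J}+2/\sqrt n\le C(m/n)^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
(a) Let $\mu$ be a Gibbs measure and $(T_t)$ a one-parameter subgroup of $G$. Theorem~\ref{thm:sparse}(a) with $\delta=\delta_0$ provides $\eps$ that does not depend on $n$. We apply Theorem~\ref{thm:core} with $E$ equal to the whole space and let $n\to\infty$. This gives $\|\mu-T_t\mu\|_{\Lambda_m}=0$ for all $m$ and $t$. A connected Lie group is generated by its one-parameter subgroups, so $\mu$ is $G$-invariant.

(b) Let $F$ be an event determined by the spins in $\Lambda_m$. The function $f(\theta):=\one_F(\theta)-\one_F(g\theta)$ is centered. By Theorem~\ref{thm:sparse}(a), Corollary~\ref{cor:power} applies to $\mu=\gamma_n^\omega$ with constants independent of $n$ and $\omega$. It gives $|\gamma_n^\omega(F)-g\gamma_n^\omega(F)|\le C(m/n)^c$.
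\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
After enlarging $C$ we may assume that $|v|\ge18$. Put $n:=|v|-2$. The square $v+\Lambda_{n+1}$ embeds in the torus and does not contain $0$. Let $\mu$ be the law of $(\theta_{v+x})_{x\in\Lambda_{n+1}}$ under $\mu_L$, extended to $\Zb^2$ by a fixed spin value. This measure is Gibbs in $\Lambda_n$ for the nearest-neighbor weight $w$. By Theorem~\ref{thm:sparse}(b), for each fixed flow it satisfies the Sparseness Condition in $\Lambda_n$ with parameters $(\eps,\delta_0)$, where $\eps$ does not depend on $L$ or $v$.

(a) Theorem~\ref{thm:core} with $m=1$ and $E$ equal to the whole space gives the bound in total variation. For $t\ge1$ the term $Ce^{-cn}$ is absorbed in the other term. Since
\[
\mu_L(a<\theta_v\le a+t)=\mu_L(\theta_v\le a+t)-\mu_L(\theta_v+t\le a+t),
\]
inequality \eqref{eq:ball} follows. Take $t=\sqrt{\log(1+|v|)}/(2C)$, which is at least $1$ for large $|v|$. Then every half-open interval of length $t$ has probability at most $1/2$. Hence $\int(\theta_v-a)^2\,d\mu_L\ge t^2/8$ for all $a\in\Rb$.

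(b) Each coordinate $f_i$ of the spin at the center of the square is a centered function for $G=SO(N)$. Conditioning on the spins outside $v+\Lambda_n$ and using Corollary~\ref{cor:power} with $m=1$, we obtain
\[
\Big|\int\theta_0\cdot\theta_v\,d\mu_L\Big|\le\sum_{i=1}^N\int|\gamma_nf_i|\,d\mu\le C|v|^{-c}.\qedhere
\]
\end{proof}

\end{document}
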